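\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\XX}{\mathfrak{X}^{1}_{\mu}(M)}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cor}{Cor}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}

\title[Rapid mixing of conservative flows]{Rapid mixing of steady conservative flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a small random perturbation of a smooth divergence-free vector field with hyperbolic singularities, on any closed connected manifold of dimension at least three, is almost surely mixing of all orders, and that its correlations decay faster than any power of time. The perturbation is $C^1$-small and independent of time, and nothing is assumed about the regular orbits. As a consequence, rapidly mixing flows which satisfy the central limit theorem are $C^1$-dense among all volume-preserving flows. In dimension three this fails for exponential mixing.
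\end{abstract}

\maketitle

\emph{keywords:} Divergence-free vector fields; Decay of correlations; Random perturbations; Central limit theorem.

\section{Introduction and statement of the results}

Throughout, $M$ is a closed connected Riemannian manifold of dimension $d\geq3$ and $\mu$ is the probability measure given by a smooth volume form. We write $\XX$ for the Banach space of divergence-free vector fields of class $C^1$, and $X^t$ for the flow of $X$.

A basic problem about these flows is whether, after an arbitrarily small perturbation, they obey statistical laws. Ergodicity is the weakest such law. Mixing says that observations made at distant times become independent, and a rate of mixing is what leads to limit theorems.

The $C^1$ theory began with Lyapunov exponents. Following Ma\~n\'e's program, Bochi \cite{Bo} and Bochi and Viana \cite{BV} showed that, for a generic conservative diffeomorphism, almost every orbit has only zero exponents or carries a dominated splitting. Bessa \cite{B1} treated three-dimensional flows, and Bessa and Rocha \cite{BR} proved the dichotomy for flows in every dimension. These theorems do not say whether different orbits have the same statistics. For diffeomorphisms, Avila, Crovisier and Wilkinson \cite{ACW} proved that a generic map with a nonzero exponent on a set of positive volume is ergodic, and Rodriguez Hertz \cite{RH} has announced a stable version. Very recently Tang and Li \cite{TL} proved that ergodicity is generic without any condition on the exponents. For flows, Bessa \cite{B2} proved that topological mixing is generic.

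Rates of mixing are more delicate for flows than for maps, because the direction of the flow is neutral. Even a mixing Axiom~A flow can mix arbitrarily slowly \cite{Po}. Dolgopyat \cite{Do} showed that \emph{rapid mixing}, that is, decay faster than any power of time, is prevalent among hyperbolic flows; see also \cite{FMT,Me}. All these results start from a hyperbolic structure. Without one, rates have been obtained for vector fields which are random \emph{in time} \cite{DKK,BBP}, where each instant brings new randomness.

Our main result needs neither hyperbolicity nor dependence on time. The vector field is drawn once, and each orbit must keep returning to it. Denote by $\|\cdot\|_\eta$ the $\eta$-H\"older norm and put
\[
\Theta(t)=\exp\bigl(-\exp\bigl((\log t)^{1/5}\bigr)\bigr),\qquad t\geq1 .
\]
This function is $O(t^{-A})$ for every $A$.

\begin{maintheorem}\label{T1}
Let $X$ be a $C^\infty$ divergence-free vector field whose singularities, if any, are hyperbolic, and let $\epsilon>0$. There is a random vector field $Y\in\XX$ with $\|Y-X\|_{C^1}<\epsilon$ which almost surely has the following property. For all $r\geq1$ and $\eta\in(0,1]$ there is $C$ such that
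\begin{multline}\label{main}
\Bigl|\int\prod_{j=0}^r\varphi_j\circ Y^{t_j}\,d\mu-\int\prod_{j\leq i}\varphi_j\circ Y^{t_j}\,d\mu\int\prod_{j>i}\varphi_j\circ Y^{t_j}\,d\mu\Bigr|\\
\leq C\,\Theta(t)\prod_{j=0}^r\|\varphi_j\|_\eta
\end{multline}
whenever $t\geq1$, $0\leq t_0\leq\dots\leq t_r\leq t^2$ and $t_{i+1}-t_i\geq t$. In particular,
\[
\Bigl|\int\varphi\cdot\psi\circ Y^t\,d\mu-\int\varphi\,d\mu\int\psi\,d\mu\Bigr|\leq C\,\Theta(t)\,\|\varphi\|_\eta\|\psi\|_\eta .
\]
\end{maintheorem}

The field $X$ may be integrable, may have KAM tori of positive measure, or may be a suspension with constant return time. The perturbation $Y-X$ is an explicit sum of independent local terms, and it vanishes near the singularities.

\begin{maintheorem}\label{T2}
There is a dense set of vector fields $Y\in\XX$ such that:
\begin{itemize}
\item $Y^t$ satisfies \eqref{main} and is mixing of all orders;
\item its spectrum on the functions of zero mean is absolutely continuous;
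\item for each H\"older function $\varphi$ of zero mean, $T^{-1/2}\int_0^T\varphi\circ Y^t\,dt$ converges in law to a centered, possibly degenerate, Gaussian variable.
\end{itemize}
\end{maintheorem}

An elementary argument shows that these theorems cannot hold with an exponential rate.

\begin{proposition}\label{P1}
If $d=3$, there is a nonempty open subset of $\XX$ in which no vector field has correlations bounded by $Ce^{-ct}\|\varphi\|_{\rm Lip}\|\psi\|_{\rm Lip}$ with $c>0$.
\end{proposition}

Theorem~\ref{T2} also turns the pointwise dichotomy of \cite{BR} into a global one.

\begin{corollary}\label{C1}
A generic $X\in\XX$ is weakly mixing. Moreover, either all its Lyapunov exponents vanish almost everywhere, or its linear Poincar\'e flow has a dominated splitting over the whole set of regular points.
\end{corollary}

We point out the limits of Theorem~\ref{T1}. The perturbation is small only in the $C^1$ topology; in high regularity KAM theory forbids such a statement. The law of $Y-X$ depends on $X$. We do not claim that $\Theta$ is the optimal rate.

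Several ideas come from Tang and Li \cite{TL}: independent, locally affine perturbations at many scales; comparison with a Markov chain up to the first close return; and the $L^2$ contraction produced by linear parts which stay random after conditioning on one orbit. Estimates for close returns and for pairs of orbits also appear in their proof, and close returns under random perturbations were studied earlier by Kaloshin and Hunt \cite{KH}. We prove all the versions that we need.

Two further steps give a rate for a flow. The first is an expansion inequality for \emph{all} sets at once, including very small sets and sets which depend on the perturbation (Proposition~\ref{expansion}). Its proof uses sprinkling, a device from percolation theory \cite{AKS}. The second step controls the neutral direction. As in \cite{Do} we exclude approximate eigenfunctions, but we do so with random delays and without invariant foliations.

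\section{Notation, definitions and basic results}

\subsection{The setting}
Fix $X$ and $\epsilon$ as in Theorem~\ref{T1} and put $D=d-1\geq2$. The letters $C$ and $c$ denote positive constants which may depend on $X$ and $\epsilon$. On $\R^D$ we use the maximum norm $|\cdot|$. For functions, $\|\cdot\|$ is the $L^2$ norm and $\|\cdot\|_{L^1}$ the $L^1$ norm.

\subsection{A cross-section}

\begin{lemma}\label{boxes}
There are finitely many disjoint flowboxes, with smooth coordinates $(z,u)\in[-5,5]^D\times[0,\ell]$ in which $X=\partial_u$ and $\mu$ has constant density, such that every regular orbit meets $(-1,1)^D\times\{0\}$ in one of them.
\end{lemma}

\begin{proof}
A small open neighborhood $U$ of the singularities contains no complete regular orbit. By compactness of $M\setminus U$, finitely many compact disks $\Delta_i$ meet all regular orbits, each lying inside a small transversal disk with coordinates in which the flux of $X$ has constant density.

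We treat the $\Delta_i$ in turn. Each point of $\Delta_i$ can be moved by the flow, for a short time, off the cubes already chosen, since these are transversal. The same time works for a small cube around the point. Finitely many of the concentric open cubes five times smaller cover $\Delta_i$. If we change the times slightly so that they are distinct, the moved cubes are disjoint. Finally we rescale the coordinates and take $\ell$ small.
\end{proof}

Let $\Sigma_R$ be the union of the cubes $[-R,R]^D\times\{0\}$ of these boxes, and let $\Sigma=\Sigma_5$. Points in different cubes are declared to be at distance $10$. The normalized flux $\nu$ is a probability on $\Sigma$ with constant density on each cube. It is preserved by the first return map $f$ of $X$, which is defined almost everywhere. Let $\tau_0>\ell$ be the return time.

\begin{lemma}\label{section}
There are $N\in\mathbb N$ and $\epsilon_0\in(0,1)$ such that:
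\begin{enumerate}
\item[(a)] $\nu\{\tau_0>t\}\leq Ce^{-ct}$.
\item[(b)] If $x_{t+1}=f(x_t')$ and $|x'_t-x_t|\leq\epsilon_0$ for $0\leq t<N$, then one of $x_0,\dots,x_N$ belongs to $\Sigma_2$.
\end{enumerate}
Let $Y\in\XX$ be close enough to $X$ and equal to $X$ outside the boxes, and let $F$ be its return map to $\Sigma$. Then, uniformly in $Y$:
\begin{enumerate}
\item[(c)] Any two cubes of $\Sigma_2$ are joined by a chain of such cubes in which consecutive ones $Q,Q'$ satisfy $\nu(Q\cap F^tQ')\geq c$ for some $|t|\leq N$.
\item[(d)] If $|x-y|\leq\epsilon_0$, there are $|t|,|t'|\leq N$ with $F^tx,F^{t'}y\in\Sigma_2$ and $|F^tx-F^{t'}y|\leq C|x-y|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $U$ as above and disjoint from $\Sigma$. By compactness there is $T_0$ such that the orbit of each point of $M\setminus U$ crosses the interior of $\Sigma_1$ at a time in $[-T_0,T_0]$.

Thus an orbit segment which misses $\Sigma$ lies in $U$, apart from two pieces of length $T_0$. A point which stays in $U$ for a time $t$ is $Ce^{-ct}$-close to a local stable manifold. That manifold has positive codimension because $\operatorname{div}X=0$. This gives (a).

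In (b), take $N\ell>2T_0+2+2\ell$ and follow the broken orbit from its middle point for a time $T_0+1$ in both directions. It makes a bounded number of jumps, so it stays $C\epsilon_0$-close to the true orbit. Hence it crosses $\Sigma_2$ if $\epsilon_0$ is small.

The saturations of the open cubes of $\Sigma_1$ are open and cover the set of regular points, which is connected. Hence these cubes are connected by finitely many tubes of orbit segments, and the tubes persist under perturbation. This gives (c). Property (d) is the uniform Lipschitz bound for the holonomy of $Y$ along segments of length at most $T_0+1$. In both cases we enlarge $N$ to bound the number of crossings of $\Sigma$.
\end{proof}

\subsection{The random vector field}
Fix a large integer $k_0$, and for $k\geq k_0$ put
\[
s_k=2^{-k},\qquad a_k=k^{-4},\qquad a_k'=2a_k/m_0,\qquad m_0=16D(N+1).
\]
A \emph{cell of generation $k$} is a point $\mathsf c$ of $\Sigma_4$ with coordinates in $s_k\Z^D$. We write $Q_{\mathsf c}(R)=\mathsf c+s_k[-R,R]^D$ and call $v=(z-\mathsf c)/s_k$ the normalized coordinate. The cells are divided into $11^D$ \emph{classes} according to $\mathsf c/s_k$ modulo $11$. Within a class the cubes $Q_{\mathsf c}(5)$ are disjoint.

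To each cell of each generation we attach uniformly distributed variables
\[
\xi_{\mathsf c}\in[-1,1]^D,\qquad j_{\mathsf c}\in\{0,1,2\},\qquad\zeta_{\mathsf c}\in\{-1,1\},
\]
all independent. We denote by $\omega$ the family of the pairs $(\xi_{\mathsf c},j_{\mathsf c})$. It will determine the return map, and the signs $\zeta_{\mathsf c}$ will affect only the return time.

\smallskip
\emph{Transversal displacements.} By cutting off stream functions we obtain smooth divergence-free fields $E_1,\dots,E_D,S_1,S_2$, supported in $(-5,5)^D$, which equal $e_1,\dots,e_D,v_2e_1,v_1e_2$ on $[-4,4]^D$. Put $S_0=0$. In the normalized coordinate, let $h_{\mathsf c}$ be the time-$a'_k$ map of $S_{j_{\mathsf c}}$ followed by the time-$a_k$ map of $\sum_i\xi_{\mathsf c,i}E_i$. Then
\begin{equation}\label{affine}
h_{\mathsf c}(v)=A_{j_{\mathsf c}}v+a_k\xi_{\mathsf c}\qquad\text{on }Q_{\mathsf c}(3),
\end{equation}
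where $A_0v=v$, $A_1v=v+a'_kv_2e_1$ and $A_2v=v+a'_kv_1e_2$.

A \emph{layer} is the product of the maps $h_{\mathsf c}$ over one class. Let $H_k$ be the composition, in a fixed order, of the layers of generation $k$. Give each layer its own interval of $u\in(0,\ell/2)$, of length proportional to $k^{-2}$, with higher generations coming earlier. Over this interval add to $X$ a smooth divergence-free field, tangent to the slices $u={\rm const}$, whose transit map is the layer. Its $C^1$ norm is at most $Ck^2a_k+Ck^4a_ks_k\leq Ck^{-2}$.

\smallskip
\emph{Delays.} Fix $\phi\in C_c^\infty((-\frac12,\frac12)^D)$ with $\partial_1\phi=1$ near the origin. Give each generation its own interval in $(\ell/2,\ell)$, of length proportional to $k^{-2}$, and a rescaled bump function $\chi_k$ on it with integral one. On $Q_{\mathsf c}(\frac12)$ times this interval put
\begin{gather*}
\Psi(z,u)=\bigl(z+\zeta_{\mathsf c}\chi_k(u)a_ks_k^2\phi(v)e_1,\ u\bigr),\\
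\det D\Psi=1+\zeta_{\mathsf c}\chi_k(u)a_ks_k\partial_1\phi(v),
\end{gather*}
and replace $X$ by $\Psi_*\bigl((\det D\Psi)^{-1}\partial_u\bigr)$. This field is divergence-free, because its flux form pulls back to a constant multiple of $dz$. It is $Ck^{-2}$-close to $X$ in $C^1$. Its transit map is the identity, and its transit time exceeds that of $X$ by $\zeta_{\mathsf c}a_ks_k\partial_1\phi(v)$.

\smallskip
Let $Y$ be the result of all these changes. The constants above do not depend on $k_0$, so $Y\in\XX$ and $\|Y-X\|_{C^1}\leq C/k_0<\epsilon$ for large $k_0$. Its return map and return time are
\[
F=f\circ h,\qquad \tau=(\tau_0+\vartheta)\circ h,
\]
where
\[
h=H_{k_0}\circ H_{k_0+1}\circ\cdots,\qquad
\vartheta(z)=\sum_{k}\sum_{\mathsf c}\zeta_{\mathsf c}\,a_ks_k\,\partial_1\phi\Bigl(\frac{z-\mathsf c}{s_k}\Bigr).
\]
We take $k_0$ so large that:
\begin{itemize}
\item Lemma~\ref{section} applies, $\tau\geq\ell/2$ and $s_{k_0}\leq\epsilon_0/2$;
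\item the layers of generations $\geq k$ move points by at most $s_k/10$ in total;
\item every composition of consecutive layers is $2$-bi-Lipschitz.
\end{itemize}
The function $\tau$ has a uniform exponential tail, and $\int\tau\,d\nu=\int\tau_0\,d\nu$. The map $\pi(x,u)=Y^u(x)$ identifies
\[
\Omega=\{(x,u):x\in\Sigma,\ 0\leq u<\tau(x)\},
\]
with the normalized measure $d\nu\,du$, with $(M,\mu)$ up to null sets.

We record one property of the maps $h_{\mathsf c}$. For a real function $w$ let $O_{\mathsf c}(w)=\inf_{m\in\R}\int_{Q_{\mathsf c}(2)}|w-m|^2d\nu$. Then
\begin{equation}\label{localP}
\int_{Q_{\mathsf c}(5)}\Var\bigl(w(h_{\mathsf c}x)\bigr)\,d\nu(x)\geq c\,a_k^2\,O_{\mathsf c}(w),
\end{equation}
the variance being taken over the variables of the cell. Indeed, condition on $j_{\mathsf c}$ and use \eqref{affine}. In normalized coordinates the left side dominates $ca_k^{-D}\iint|w(v)-w(v')|^2$, integrated over the pairs in $[-2,2]^D$ with $|v-v'|\leq a_k$. Now divide this cube into cubes of side $a_k/2$ and apply the Poincar\'e inequality of the resulting grid.

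\subsection{Refreshing a generation}
Let $h'$ be obtained from $h$ by replacing $H_k$ with an independent copy, and put $J_k=h^{-1}\circ h'$. This random map preserves $\nu$ and moves points by at most $s_k$. Moreover,
\begin{equation}\label{density}
\text{for $x\in\Sigma_3$, the law of $J_kx$ given $\omega$ has density at most $C(a_ks_k)^{-D}$.}
\end{equation}
To see this, take a cell $\mathsf c$ within $s_k/2$ of $x$, condition on everything except the new $\xi_{\mathsf c}$, and use \eqref{affine}.

We shall consider finite sequences in $\Sigma$ in which each step is declared in advance to be \emph{plain}, $x\mapsto Fx$, or \emph{refreshed}, $x\mapsto FJ_kx$. Each refreshed step has its own independent copy of $H_k$. We call $x$ the \emph{input} of the step. The \emph{arc} of the step is the orbit segment from $x$ to the next point, for the field $Y$ or for the field with $H_k$ replaced.

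\begin{lemma}\label{refresh}
Consider finitely many such sequences, with initial points independent of all the variables above, and distinguish one step. On the event that its input is at distance at least $20s_k$ from all other inputs, the joint law of all points and arcs is the same whether this step is plain or refreshed.
\end{lemma}

\begin{proof}
A step with input $x$ uses, in $H_k$, only the set $\mathcal C(x)$ of cells within $6s_k$ of $x$. Let $x$ be the distinguished input, and fix a set of cells $\mathcal C$. Consider the event that $\mathcal C(x)=\mathcal C$ and that the earlier inputs of the same sequence are at distance at least $20s_k$ from $x$. This event, and the point $x$ on it, do not depend on the variables of $\mathcal C$. Exchanging these variables with their copies preserves the probability. When all other inputs are $20s_k$ away from $x$, the exchange turns one version into the other. Now sum over $\mathcal C$.
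\end{proof}

\subsection{An auxiliary Markov chain}
From now on $K$ is a large integer and $\delta=s_K$. Given $\omega$, consider the Markov chain on $\Sigma$ which moves from $x$ to $x'=Fx$ or to $x'=J_KFx$, with equal probabilities. It preserves $\nu$. Let $Pw(x)=\E\,w(x')$ be its operator. For a real function $\theta$ and a complex function $w$ put
\[
\En_\theta(w)=\bigl(\E\,|w(x')-e^{i\theta(x)}w(x)|^2\bigr)^{1/2},\qquad \partial W=\En_0(1_W)^2,
\]
where $x$ has law $\nu$ and $\omega$ is fixed. If $|\psi|=|\psi'|=1$, then
\begin{equation}\label{product}
\En_{\theta+\theta'}(\psi\psi')\leq\En_\theta(\psi)+\En_{\theta'}(\psi').
\end{equation}

Let $Z_t$ be the Markov process on $\Omega$ in which $u$ grows at unit speed and $(x,\tau(x))$ is followed by $(x',0)$. It preserves the measure of $\Omega$. We denote its semigroup by $\mathcal P_t$.

The arc of a refreshed step with input $y$ has duration $\tau(J_Ky)$. It stays within $C\delta$ of $Y^u(J_Ky)$, and coincides with it after the layers of generation $K$. Thus $\pi Z_t$ stays within $C\delta$ of a concatenation of plain and refreshed arcs. In particular,
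\begin{equation}\label{speed}
\dist(\pi Z_{t+u},\pi Z_t)\leq C(u+\delta).
\end{equation}

\section{Proof of Theorem~\ref{T1}}

The proof rests on the next two results, which are proved in Section~\ref{MPL}.

\begin{lemma}[Close returns]\label{returns}
There is $C$ such that, with $\Lambda(n,K)=\exp(C\log^2(nK))$, we have
\[
\E\,\nu\{x:|F^qx-x|<\rho\}\leq\Lambda(n,K)\,\rho^D\qquad(1\leq q\leq n,\ \rho\geq\delta).
\]
\end{lemma}

\begin{proposition}[Expansion]\label{expansion}
There is $C_0\geq1$ such that, with $\gamma=\exp(-C_0\log^2K)$, almost surely for all large $K$,
\[
\partial W\geq\gamma\,(\nu(W)-\delta)\qquad\text{for every measurable $W$ with }\nu(W)\leq\tfrac12 .
\]
\end{proposition}

We draw one consequence from each. Take two sequences of $n$ steps, with independent initial points of law $\nu$, and refresh any of the steps in generation $K$. By Lemma~\ref{refresh}, on the event that all inputs are $20\delta$-separated, the law does not depend on which steps are refreshed. So neither does the probability of the complement, and Lemma~\ref{returns} gives
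\begin{equation}\label{sep}
\Prob(\text{the inputs are not $20\delta$-separated})\leq Cn^2\Lambda(n,K)\,\delta^D .
\end{equation}

The proposition gives, by Cheeger's argument (see \cite{LS}),
\begin{equation}\label{poincare}
\Bigl\|w-\int w\,d\nu\Bigr\|^2\leq C\gamma^{-2}\En_0(w)^2+C\delta\|w\|_\infty^2 .
\end{equation}
Indeed, we may assume that $w$ is real. Let $w_1$ be the positive or the negative part of $w$ minus a median. Then
\begin{align*}
\gamma\bigl(\|w_1\|^2-\delta\|w_1\|_\infty^2\bigr)&\leq\int_0^\infty\partial\{w_1^2>t\}\,dt\\
&=\E\,|w_1(x')^2-w_1(x)^2|\leq2\,\En_0(w)\|w_1\|,
\end{align*}
and \eqref{poincare} follows.

\subsection{Approximate eigenfunctions}
Put $n_1=\lceil\gamma^{-5}\rceil$. Let $\sigma$ be the largest power of $2$ not exceeding $(K^2n_1\Lambda(n_1,K))^{-1}$, and let $\alpha=\sigma^D$. Since $\alpha\geq\exp(-C\log^4K)$, every positive power of $\delta$ is negligible compared with every power of $\alpha$.

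\begin{lemma}\label{cube}
Almost surely, for all large $K$ there is a dyadic cube $B\subset\Sigma_2$ of side $\sigma$, depending only on $\omega$, with the following property. If $\theta$ vanishes outside $B'=h^{-1}B$, and $\En_\theta(\psi)\leq\alpha^2$ for some $\psi$ with $|\psi|=1$, then
\[
\int|e^{i\theta}-1|\,d\nu\leq CK^{-2}\alpha .
\]
\end{lemma}

\begin{proof}
Let $(x_t)_{t\in\Z}$ be the stationary chain. By \eqref{sep} and Lemma~\ref{returns}, the probability that $|x_t-x_0|\leq2\sigma$ for some $1\leq t\leq n_1$, averaged over $\omega$, is at most $Cn_1^2\Lambda(n_1,K)\sigma^D\leq CK^{-4}$. By Borel--Cantelli this probability is almost surely at most $K^{-2}$ for large $K$. Each set $B'$ has diameter at most $2\sigma$. Averaging over the cubes, we find $B$ with
\begin{equation}\label{few}
\Prob\bigl(x_0\in B'\text{ and }x_t\in B'\text{ for some }0<|t|\leq n_1\bigr)\leq CK^{-2}\alpha .
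\end{equation}
Here negative times contribute as much as positive ones, by stationarity.

Let $m=\int\psi\,d\nu$. Since $\En_0(\psi)\leq\alpha^2+2\nu(B)^{1/2}$, inequality \eqref{poincare} gives $\|\psi-m\|\leq C\gamma^{-1}\alpha^{1/2}$.

Choose $t$ uniformly in $\{1,\dots,n_1\}$. On the event $x_0\in B'$, the point $x_t$ has density $w=n_1^{-1}\sum_{j=1}^{n_1}P^{*j}1_{B'}$. We have $0\leq w\leq1$, $\int w\,d\nu=\nu(B)$ and
\[
\En_0(w)^2=2\langle w,w-P^*w\rangle\leq C\alpha/n_1 .
\]
By \eqref{poincare}, $\|w\|^2\leq C\gamma^3\alpha$. The same holds for $x_{-t}$, with $P$ in place of $P^*$. By the Cauchy--Schwarz inequality,
\[
\E\bigl[1_{B'}(x_0)\,|\psi(x_t)-\psi(x_{-t})|\bigr]\leq C\gamma^{1/2}\alpha .
\]
On the other hand,
\[
\E\,\Bigl|\psi(x_t)-\exp\Bigl(i\sum_{j=-t}^{t-1}\theta(x_j)\Bigr)\psi(x_{-t})\Bigr|\leq2n_1\alpha^2 .
\]
If $x_0\in B'$, the sum equals $\theta(x_0)$ outside the event in \eqref{few}. Adding the three errors proves the lemma.
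\end{proof}

\begin{lemma}\label{eigen}
Almost surely, for all large $K$ there is no pair $(\lambda,w)$ with $\lambda\in\R$, $|\lambda|\leq\delta^{-1/2}$, $\|w\|=1$, $\|w\|_\infty\leq\delta^{-1/4}$ and
\[
\En_{\lambda\tau}(w)\leq\alpha^6,\qquad\Bigl|\int_\Sigma w(x)\int_0^{\tau(x)}e^{i\lambda u}\,du\,d\nu(x)\Bigr|\leq\alpha .
\]
\end{lemma}

\begin{proof}
Fix $\omega$ and $K$ for which \eqref{poincare} and Lemma~\ref{cube} hold. Call $\lambda$ \emph{resonant} if $\En_{\lambda\tau}(\psi)<\alpha^2/2$ for some $\psi$ with $|\psi|=1$.

Suppose that $\sigma^{-2}\leq|\lambda|\leq\delta^{-1}$. Choose $l\in[k_0,K]$ with $\frac14\leq|\lambda|a_ls_l\leq1$. Then $s_l\leq K^4\sigma^2$. The number $n_2$ of cubes $Q_{\mathsf c}(\frac12)$ of generation $l$ inside $B$ is comparable to $\alpha s_l^{-D}$, so $n_2\geq K^2$.

Fix all signs except those of these $n_2$ cells. Suppose that $\lambda$ is resonant for two choices of the remaining signs, with return times $\tau$ and $\tau'$. By \eqref{product}, Lemma~\ref{cube} applies to $\theta=\lambda(\tau-\tau')$. Each cell where the signs differ gives a set of measure at least $cs_l^D$ on which $\frac12\leq|\theta|\leq2$. Thus the two choices differ in at most $CK^{-2}n_2$ places. The resonant choices therefore lie in a Hamming ball of radius $n_2/10$, and have probability at most $e^{-cK^2}$. By Borel--Cantelli, almost surely for large $K$,
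\begin{equation}\label{nores}
\text{no $\lambda\in\delta\Z$ with $\sigma^{-2}\leq|\lambda|\leq\delta^{-1}$ is resonant.}
\end{equation}

Now let $(\lambda,w)$ be as in the statement. Since $\En_0(|w|)\leq\alpha^6$, inequality \eqref{poincare} gives $\||w|-1\|\leq C\gamma^{-1}\alpha^6$. Write $w=|w|\psi$ with $|\psi|=1$. Then $\En_{\lambda\tau}(\psi)\leq\alpha^5$.

If $|\lambda|\geq\gamma^2$, let $j\geq1$ be the least integer with $j|\lambda|\geq2\sigma^{-2}$. Then $j\leq\alpha^{-2}$ and $j|\lambda|\leq\delta^{-1/2}$. By \eqref{product}, $\En_{j\lambda\tau}(\psi^j)\leq\alpha^3$. Rounding $j\lambda$ to $\delta\Z$ adds at most $\delta\|\tau\|$, which contradicts \eqref{nores}.

If $|\lambda|<\gamma^2$, then $\En_0(\psi)\leq C\gamma^2$. By \eqref{poincare}, $w$ is within $C\gamma$ in $L^2$ of a constant of modulus one. Also $\int_0^\tau e^{i\lambda u}du$ is within $C\gamma^2$ of $\tau$ in $L^2$. As $\int\tau\,d\nu\geq\ell$, this contradicts the last inequality of the statement.
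\end{proof}

\subsection{Decay for the Markov process}
Put $\kappa=1/100$. The next argument is a variant of the Plancherel proof of the Gearhart--Pr\"uss theorem \cite{Pr}.

\begin{lemma}\label{decay}
There is $C_1$ such that, with $T_K=\exp(C_1\log^4K)$, the following holds almost surely for all large $K$. If $|\Phi|\leq1$ on $\Omega$ and
\[
|\mathcal P_{t+u}\Phi-\mathcal P_t\Phi|\leq\delta^{-\kappa}(u+\delta)\qquad(t,u\geq0),
\]
then $\|\mathcal P_t\Phi-\int\Phi\|\leq2\delta^\kappa$ for all $t\geq T_K$.
\end{lemma}

\begin{proof}
Replace $\Phi$ by $\delta^{-1}\int_0^\delta\mathcal P_u\Phi\,du-\int\Phi$; the averaging costs at most $2\delta^{1-\kappa}$. Now $\Phi$ has zero mean, $|\Phi|\leq2$, and $t\mapsto\mathcal P_t\Phi$ is $2\delta^{-\kappa}$-Lipschitz. These properties are preserved by the semigroup. Put $T=\alpha^{-13}$. It suffices to prove
\[
\|\mathcal P_{4T}\Phi\|\leq\max\{\delta^\kappa,\|\Phi\|/2\}
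\]
and to iterate this $K$ times. Suppose it fails, and let $\rho=\|\mathcal P_{4T}\Phi\|$. Then $\rho>\delta^\kappa$ and $\|\Phi\|<2\rho$.

Put $q(t,x)=\mathcal P_t\Phi(x,0)$. For $t\geq0$ we have
\[
\mathcal P_t\Phi(x,u)=q(t+u,x),\qquad q(t+\tau(x),x)=\bigl(Pq(t,\cdot)\bigr)(x).
\]
The set $\{\tau>K^2\}$ has measure at most $Ce^{-cK^2}$, and its contribution to each estimate below is negligible. Elsewhere $\ell/2\leq\tau\leq K^2$. As $\|\mathcal P_t\Phi\|$ is nonincreasing,
\begin{equation}\label{qbounds}
\int_T^{5T}\|q(t,\cdot)\|^2dt\leq CT\rho^2,\qquad\int_{2T}^{3T}\|q(t,\cdot)\|^2dt\geq cK^{-2}T\rho^2 .
\end{equation}
Let $\chi$ vanish outside $[T,4T]$, equal one on $[2T,3T]$, and be affine in between. Define
\begin{gather*}
w_\lambda=\int\chi(t)q(t,\cdot)e^{-i\lambda t}dt,\\
r_\lambda=e^{-i\lambda\tau}Pw_\lambda-w_\lambda,\qquad r'_\lambda=\int_\Sigma w_\lambda\int_0^\tau e^{i\lambda u}du\,d\nu .
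\end{gather*}
Then $r_\lambda(x)$ is the Fourier transform of $(\chi(t-\tau(x))-\chi(t))\,q(t,x)$. Because $\mathcal P_t\Phi$ has zero mean, $r'_\lambda$ is the Fourier transform of
\[
\int_\Sigma\int_0^{\tau(x)}\bigl(\chi(t+u)-\chi(t)\bigr)q(t+u,x)\,du\,d\nu(x).
\]
Plancherel's theorem and \eqref{qbounds} give
\begin{gather*}
\int\|w_\lambda\|^2d\lambda\geq cK^{-2}T\rho^2,\qquad\int\lambda^2\|w_\lambda\|^2d\lambda\leq CT\delta^{-2\kappa},\\
\int\bigl(\|r_\lambda\|^2+|r'_\lambda|^2\bigr)d\lambda\leq CK^8\rho^2/T .
\end{gather*}
The frequencies with $|\lambda|>\delta^{-3\kappa}$ or $\|w_\lambda\|<\delta^{4\kappa}$ contribute at most $CT\delta^{4\kappa}$ to the first integral, which is less than half of it. Hence some other $\lambda$ satisfies
\[
\|r_\lambda\|+|r'_\lambda|\leq CK^5T^{-1}\|w_\lambda\|\leq\tfrac12\alpha^{12}\|w_\lambda\| .
\]
The function $w=w_\lambda/\|w_\lambda\|$ has $\|w\|_\infty\leq6T\delta^{-4\kappa}\leq\delta^{-1/4}$ and
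\[
\En_{\lambda\tau}(w)^2=2-2\operatorname{Re}\langle e^{-i\lambda\tau}Pw,w\rangle\leq\alpha^{12}.
\]
This contradicts Lemma~\ref{eigen}.
\end{proof}

\subsection{Return to the deterministic flow}
Fix $r$ and put $T'=4T_{K+1}^2$. For Lipschitz functions with $|\varphi_j|\leq1$ and times $t_j\in[0,T']$, let
\[
\Cor=\int\prod_j\varphi_j\circ Y^{t_j}d\mu=\frac1{\int\tau_0\,d\nu}\int_\Sigma\int_0^{\tau(x)}\prod_j\varphi_j(Y^{u+t_j}x)\,du\,d\nu(x).
\]
Define $\Cor'$ by the last formula, with the orbit of $x$ replaced by a concatenation of arcs in which every step after the first is refreshed in generation $K$ with probability $\frac12$. We average over these choices and over the copies. Finally put $\Cor''=\E\prod_j\varphi_j(\pi Z_{t_j})$ for the stationary process, with $Y$ fixed. Then
\[
|\Cor'-\Cor''|\leq C\delta\sum_j\operatorname{Lip}\varphi_j .
\]

Each of $\E(\Cor^2)$, $\E(\Cor\cdot\Cor')$ and $\E((\Cor')^2)$ is the expectation of the same function of two sequences of $n\leq CT'$ arcs, starting at independent points $x$ and $y$. This function is bounded by $C\tau(x)\tau(y)$. The three laws agree when the inputs are $20\delta$-separated. By \eqref{sep} and the Cauchy--Schwarz inequality,
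\[
\E\,(\Cor-\Cor')^2\leq C\bigl(n^2\Lambda(n,K)\delta^D\bigr)^{1/2}\leq\delta^{2/3}
\]
for large $K$, since $D\geq2$ and $\Lambda(n,K)\leq\exp(C\log^8K)$.

Put $\varrho=\delta^{1/(200(d+1)(r+1))}$. Take a partition of unity on $M$ with bounded overlap, made of at most $C\varrho^{-d}$ functions, each $C\varrho^{-1}$-Lipschitz with support of diameter at most $\varrho$. Choose the $\varphi_j$ among these functions and the $t_j$ in $\varrho\Z\cap[0,T']$. There are at most $\delta^{-1/10}$ choices. By Markov's inequality and Borel--Cantelli, almost surely for large $K$ the sum of $|\Cor-\Cor''|$ over all choices is at most $\delta^{1/5}$. By multilinearity,
\begin{equation}\label{compare}
|\Cor-\Cor''|\leq\delta^{1/5}
\end{equation}
for these times and for all combinations of the partition of unity with coefficients in $[-1,1]$. The constant $1$ is such a combination, so \eqref{compare} also covers products with fewer factors.

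Let $t$ in \eqref{main} be large, and choose $K$ with $2T_K\leq t<2T_{K+1}$. Assume that the $\varphi_j$ are real and $\|\varphi_j\|_\eta\leq1$. At a cost $C_r\varrho^\eta$ we may replace the $\varphi_j$ by such combinations and round the times down to $\varrho\Z$. By \eqref{speed}, Lemma~\ref{decay} applies to
\[
\Phi(z)=\E\Bigl[\,\prod_{j>i}\varphi_j(\pi Z_{t_j-t_{i+1}})\Bigm|Z_0=z\Bigr].
\]
By the Markov property, $\Cor''$ differs by at most $2\delta^\kappa$ from the product of the corresponding quantities for $j\leq i$ and for $j>i$. By \eqref{compare}, the left side of \eqref{main} is at most $C_r\varrho^\eta=C_r\exp(-c_{r,\eta}K)$. Since $K\geq\exp(c(\log t)^{1/4})$, this is $O(\Theta(t))$. Bounded values of $t$ are absorbed in the constant, and Theorem~\ref{T1} is proved. \qed

\section{Proof of Theorem~\ref{T2}}

Smooth fields are dense in $\XX$ by Zuppa's theorem \cite{Z}. For $d\geq3$, the fields whose singularities are all hyperbolic form an open and dense set \cite{Ro}. By Theorem~\ref{T1}, the fields satisfying \eqref{main} are therefore dense. Let $Y$ be one of them.

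Given $t_0\leq\dots\leq t_r$, let $t$ be the largest gap. Then $t_r-t_0\leq rt\leq t^2$ as soon as $t\geq r$, so \eqref{main} splits the correlation at that gap. Induction on $r$ and approximation by H\"older functions give mixing of all orders.

The spectral measure of a H\"older function of zero mean has a rapidly decreasing Fourier transform, hence a smooth density. These functions are dense among those of zero mean, so the spectrum is absolutely continuous.

For the central limit theorem we use the method of cumulants, as in \cite{BG}. The joint cumulant of $\varphi\circ Y^{t_0},\dots,\varphi\circ Y^{t_r}$ is a polynomial in the moments of subfamilies, and it vanishes if all these moments factor across a given gap. Applying \eqref{main} to the subfamilies at the largest gap, we bound it by $C\Theta((t_r-t_0)/r)$ when $t_r-t_0\geq r^2$. Hence each cumulant of $\int_0^T\varphi\circ Y^tdt$ is $O(T)$. After division by $T^{1/2}$, the cumulants of order at least three tend to zero, and the variance tends to $\int_\R\int\varphi\cdot\varphi\circ Y^t\,d\mu\,dt$. So all moments converge to those of a Gaussian law. \qed

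\section{Proof of Proposition~\ref{P1} and of Corollary~\ref{C1}}

Let $d=3$. The fields with a closed orbit $\mathcal O$ whose multipliers are not real form an open set. It is nonempty, since such a field can be built inside a solid torus. The multipliers have modulus one, because volume is preserved. So for each $a>0$, a point at distance $\rho$ from $\mathcal O$ stays within $C_a\rho e^{at}$ of it up to time $t$, as long as this number is small.

Let $t$ be large, $\rho=e^{-2at}$ and $\varphi=\max\{0,1-\dist(\cdot,\mathcal O)/\rho\}$. Let $\psi$ be a cutoff function equal to one within distance $C_ae^{-at}$ of $\mathcal O$ and to zero beyond twice that distance. The correlation at time $t$ equals $(1-\int\psi\,d\mu)\int\varphi\,d\mu\geq c\rho^2$, while $\|\varphi\|_{\rm Lip}\|\psi\|_{\rm Lip}\leq C\rho^{-2}$. The quotient is at least $ce^{-8at}$. As $a$ is arbitrary, Proposition~\ref{P1} follows. \qed

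\medskip

A flow is weakly mixing if and only if its square on $M\times M$ is ergodic. This means that, for each $\varphi$ in a countable dense family of continuous functions of zero mean on $M\times M$, the infimum over $T$ of the $L^2$ norm of the time-$T$ average of $\varphi$ is zero. This is a $G_\delta$ condition on $X$, and by Theorem~\ref{T2} it is dense.

By \cite[Theorem 1]{BR}, a generic $X$ has two invariant sets whose union has full measure, such that all exponents vanish on the first and each orbit of the second has a dominated splitting for the linear Poincar\'e flow. By ergodicity one of them has full measure. If it is the second, it contains a dense orbit. A dominated splitting over an orbit extends to the regular points of its closure \cite[Section 2]{BR}, and the corollary follows. \qed

\section{Main perturbation lemmas}\label{MPL}

This section concerns only the return map, so the signs $\zeta_{\mathsf c}$ play no role.

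\subsection{Proof of Lemma~\ref{returns}}
Let $R(n)$ be the least number $\geq1$ such that
\[
\E\,\nu\{|F^qx-x|<\rho\}\leq R(n)\rho^D\qquad(1\leq q\leq n,\ \rho\geq\delta),
\]
and let $R(0)=1$. If $\rho>\epsilon_0/2$ the bound $C\rho^D$ is trivial, so assume that $\rho\leq\epsilon_0/2$.

Write $x_t=F^tx$, and suppose that $|x_q-x_0|<\rho$. Lemma~\ref{section}(b) applies to the periodic sequence $x_1,\dots,x_q,x_1,\dots$. Hence $x_m\in\Sigma_3$ for some $0\leq m<q$. If $q\geq6N+6$ we can take $q/3\leq m\leq2q/3$. Fix $m$, put $q'=\max\{m,q-1-m\}$, and let $\Delta$ be the distance from $x_m$ to the other inputs among $x_0,\dots,x_{q-1}$, with $\Delta=\infty$ if $q=1$.

The event $\Delta<20\delta$ has probability at most $qR(q')(20\delta)^D$. Otherwise, let $k\in[k_0,K]$ be the least integer with $\Delta\geq20s_k$. For each $k$, Lemma~\ref{refresh} allows us to refresh step $m$ in generation $k$. Then $x_t=F^{t-m}\tilde x$ for $t>m$, where $\tilde x=J_kx_m$. By \eqref{density}, at the price of a factor $C(a_ks_k)^{-D}$, we may bound probabilities by treating $x_0$ and $\tilde x$ as independent points of law $\nu$.

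If $k=k_0$, integration in $\tilde x$ of the condition $|x_q-x_0|<\rho$ gives $C\rho^D$. If $k>k_0$, then $|x_j-x_m|<40s_k$ for some input with $j\neq m$. There are two cases.
\begin{itemize}
\item If $j<m$, integrate first in $\tilde x$, which gives $C\rho^D$. The return from $x_j$ to $x_m$ has probability at most $R(q')(40s_k)^D$.
\item If $j>m$, then $|F^{j-m}\tilde x-\tilde x|<41s_k$. Integrate first in $x_0$, which gives $C\rho^D$. The return of $\tilde x$ has probability at most $R(q')(41s_k)^D$.
\end{itemize}
In both cases the shorter return cancels the factor $s_k^{-D}$. Summing over $m$, $j$ and $k$ we obtain
\[
R(n)\leq Cn^2K^{4D+1}R(n'),
\]
where we may take $n'=n-1$ always, and $n'=\lfloor2n/3\rfloor$ for $n\geq9N+9$. After at most $C\log(2n)$ iterations we reach $R(0)$. Hence $R(n)\leq\exp(C\log^2(nK))$. \qed

\subsection{Pairs of orbits}
For the rest of the paper $n=K^{10}$. We first note that the matrices in \eqref{affine} satisfy
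\begin{equation}\label{shear}
\Bigl\|\frac13\sum_{j=0}^2w\circ A_j\Bigr\|^2\leq(1-c_1a_k^2)\|w\|^2\qquad\text{in }L^2(\R^D),
\end{equation}
for some $c_1>0$.

This is the usual ping-pong argument. Let $\|w\|=1$. Since $2/a'_k$ is an integer, $\hat A_j=A_j^{2/a_k'}$ is the shear by $2$ for $j=1,2$. Put $\Delta=\max_j\|w\circ\hat A_j-w\|$. The images of $\{|v_1|<|v_2|\}$ under $\hat A_1^i$, $0\leq i\leq3$, are disjoint. So the norm of $w$ on this set is at most $\frac12+3\Delta$. The same holds on $\{|v_2|<|v_1|\}$, whence $\Delta\geq1/15$. Thus $\|w\circ A_j-w\|\geq a'_k/30$ for some $j$, which implies \eqref{shear}.

\begin{lemma}\label{pairs}
We have
\[
\E\,(\nu\times\nu)\bigl\{|x-y|\leq2\delta,\ |F^nx-F^ny|\leq2\delta\bigr\}\leq\exp(C\log^2K)\,\delta^{2D}.
\]
\end{lemma}

\begin{proof}
Let $\Delta_x$ be the least distance between two of the inputs $x_0,\dots,x_{n-1}$ of the orbit of $x$, and define $\Delta_y$ likewise. By symmetry we assume $\Delta_y\leq\Delta_x$. The pairs with $\Delta_y<100\delta$ contribute at most $Cn^2\Lambda(n,K)\delta^{2D}$, by Lemma~\ref{returns}. For the other pairs let $k\in[k_0,K]$ be the least integer with $\Delta_y\geq100s_k$. Fix $k$ and put $\rho=s_k/100$.

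\smallskip
\emph{Case 1: some input $x_t\in\Sigma_3$ is at distance at least $\rho$ from all inputs of $y$.} Refresh this step in generation $k+11$. By \eqref{density}, at the price of a factor $C(a_ks_k)^{-D}$, the two parts of the orbit of $x$ have independent initial points. Integration in these two points gives $C\delta^{2D}$. If $k>k_0$, the remaining condition $\Delta_y<200s_k$ has probability at most $Cn^2\Lambda(n,K)s_k^D$. If $k=k_0$, then $s_k$ is a constant. Summing over $t$ and $k$ gives the required bound.

\smallskip
\emph{Case 2: each input of $x$ in $\Sigma_3$ is within $\rho$ of an input of $y$.} Recall that both orbits have $100s_k$-separated inputs. We show that this event has probability at most $Ce^{-cK^2}$, which is negligible compared with $\delta^{2D}$.

Fix $y$ and all generations other than $k$. Reveal generation $k$ step by step along the orbit of $y$, stopping if separation fails; each step then uses cells not seen before. If $y_t\in\Sigma_3$, choose a cell $\mathsf c_t$ within $s_k/2$ of $y_t$. Let $v_t$ and $v_t'$ be the normalized positions just before and after $h_{\mathsf c_t}$, so that $|v_t|\leq1$. Call $t$ \emph{neutral} if $|v'_t-v_t|\leq a_k-a'_k$.

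By \eqref{affine}, given the past and the other cells, the pair $(j_{\mathsf c_t},v'_t)$ has constant density on the neutral event. So $t$ is neutral with probability
\[
(1-2/m_0)^D\geq1-\frac1{8(N+1)},
\]
and in that case $j_{\mathsf c_t}$ is uniform given $v'_t$. At a neutral time we reveal only $v'_t$ in the cell $\mathsf c_t$, and keep the label $j_{\mathsf c_t}$ hidden. We reveal all other variables. Given this information, the hidden labels are independent and uniform, and they determine $F$. Outside an event of probability $e^{-cn}$, at most $n/(4(N+1))$ of the times with $y_t\in\Sigma_3$ are not neutral.

For each neutral $t$ with $y_t\in\Sigma_{5/2}$, let $B_t\subset B_t'\subset\Sigma_3$ be the balls of radii $\rho$ and $20\rho$ around $y_t$. The balls $B'_t$ are disjoint. By Lemma~\ref{section}(b), at least $\lfloor n/(N+1)\rfloor$ inputs of $x$ lie in $\Sigma_2$, and in Case 2 they are close to distinct inputs of $y$. Consequently at least $n/(2(N+1))$ inputs of $x$ lie in $\bigcup B_t$, and none lies in $\bigcup(B_t'\setminus B_t)$.

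As long as its inputs are separated, the orbit of $x$ uses each hidden label at most once. As in Lemma~\ref{refresh}, we may therefore draw the hidden labels anew at each step. The orbit becomes a Markov chain with operator $\mathcal Tw=\E\,w\circ F$, the average being over the hidden labels.

On $B'_t$ the map $F$ is a composition of three measure-preserving maps. The first is fixed, $2$-bi-Lipschitz, and sends $y_t$ to $v_t$. The second is $v\mapsto v'_t+A_{j_{\mathsf c_t}}(v-v_t)$. The third is fixed. For each label, the image of $B_t$ under the first two maps lies in the ball of radius $3\rho$ (in the original units) around $v'_t$, and the image of $B_t'$ contains this ball. Compose $w$ with the third map, restrict it to this ball, and apply \eqref{shear}. We obtain
\[
\int_{B_t}|\mathcal Tw|^2d\nu\leq(1-c_1a_k^2)\,\E\int_{B_t'}|w\circ F|^2d\nu .
\]
Let the weight $\mathsf w$ equal $(1-c_1a_k^2)^{-1/2}$ on $\bigcup B_t$, zero on $\bigcup(B'_t\setminus B_t)$, and one elsewhere. Using Jensen's inequality outside $\bigcup B_t'$, we find $\|\mathsf w\,\mathcal Tw\|\leq\|w\|$ for all $w$. Therefore
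\[
\E\prod_{t<n}\mathsf w(x_t)=\int(\mathsf w\mathcal T)^n1\,d\nu\leq1 .
\]
On our event the product is at least $\exp(ca_K^2n)=\exp(cK^2)$, and Markov's inequality concludes the proof.
\end{proof}

Let $S$ be the conditional expectation on the partition of $\Sigma$ into dyadic cubes of side $\delta$. For a measure-preserving map $T$, write $U_Tw=w\circ T$. The Hilbert--Schmidt norm of $SU_T^nS$ satisfies
\[
\|SU_T^nS\|_{HS}^2=\sum_{Q,Q'}\frac{\nu(Q\cap T^{-n}Q')^2}{\nu(Q)\nu(Q')},
\]
the sum being over the cubes of the partition. By Lemmas~\ref{returns} and \ref{pairs} we can fix $L=\exp(C\log^2K)$ such that
\begin{equation}\label{HS}
L\geq11^Dn\Lambda(n,K),\qquad \E\,\|SU_T^nS\|_{HS}^2\leq L
\end{equation}
whenever $T$ is conjugate to $F$ or to $F^{-1}$ by a composition of consecutive layers. The bound is far smaller than any negative power of $\delta$. This is what will make almost invariant sets few.

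\subsection{Oscillation of sets}
For a set $W\subset\Sigma$, a cube $Q$ and $R\leq3$, put
\begin{gather*}
m(W,Q)=\min\{\nu(Q\cap W),\nu(Q\setminus W)\},\qquad b_l(W,R)=\sum_{\mathsf c\in\Sigma_R}m(W,Q_{\mathsf c}(1)),\\
\osc W=\delta^{-D}(\nu\times\nu)\{|x-y|\leq2\delta,\ 1_W(x)\neq1_W(y)\},
\end{gather*}
where the sum runs over cells of generation $l$.

Call a cell black if $W$ occupies at least half of $Q_{\mathsf c}(1)$, and white otherwise. Two adjacent cells of different colors contribute at least $cs_l^D$ to the sum, since their cubes overlap. Considering separately the cases of one color and of two colors, we get, for each fixed integer $j$,
\begin{equation}\label{chain}
m(W,Q_{\mathsf c}(j))\leq C_j\sum_{\mathsf c'\in Q_{\mathsf c}(j)}m(W,Q_{\mathsf c'}(1)).
\end{equation}

\begin{lemma}\label{sets}
Let $v=\nu(W)\leq\frac12$. For large $K$:
\begin{enumerate}
\item[(a)] $\nu(FW\triangle W)+\osc W\leq Ca_K^{-2}\,\partial W$;
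\item[(b)] if $\partial W\leq cv$, then $b_l(W,2)\geq c\min\{v,s_lv^{1-1/D}\}$ for all $l\geq k_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By the definition of the chain, both $\nu(FW\triangle W)$ and $\Prob(1_W(J_Kx)\neq1_W(x))$ are at most $2\partial W$. Condition on the copy of $H_K$ outside one class. Then $J_K=\Phi_2\circ g\circ\Phi_1$, where $g$ is the random layer of this class and $\Phi_1,\Phi_2$ are fixed measure-preserving maps which move points by less than $\delta$. We have
\[
O_{\mathsf c}(1_W\circ\Phi_2)\geq\tfrac12m(\Phi_2^{-1}W,Q_{\mathsf c}(2))\geq\tfrac12m(W,Q_{\mathsf c}(1)).
\]
Using \eqref{localP} and summing over the classes, we get $b_K(W,3)\leq Ca_K^{-2}\partial W$.

Take a pair $(x,y)$ counted in $\osc W$, and apply Lemma~\ref{section}(d). Either $1_W$ changes along the orbit of $x$ or of $y$ within $N$ steps, or $(F^tx,F^{t'}y)$ is a pair in $\Sigma_2$, at distance at most $C\delta$, with exactly one point in $W$. Pairs of the first kind have measure at most $C\delta^D\nu(FW\triangle W)$. Pairs of the second kind have measure at most $C\delta^Db_K(W,3)$, by \eqref{chain} and the invariance of $\nu$.

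(b) Let $v'$ be the maximum of $m(W,Q)$ over the cubes $Q$ of $\Sigma_2$. We claim that $v\leq C(v'+\partial W)$. We may assume that $v'+\partial W$ is small. By Lemma~\ref{section}(c), the same set $W'\in\{W,\Sigma\setminus W\}$ is then the smaller one in every cube of $\Sigma_2$. Each orbit visits $\Sigma_2$ within $N$ steps, so
\[
v\leq\nu(W')\leq\sum_{t=0}^N\nu(W'\cap F^{-t}\Sigma_2)\leq C(v'+\partial W).
\]
This proves the claim, and hence $v'\geq cv$.

Consider a cube realizing $v'$. If $b_l(W,2)\leq v'/2$, this cube contains at least $cv's_l^{-D}$ cells of each color. By the isoperimetric inequality in a grid \cite{BL}, it contains at least $c(v's_l^{-D})^{1-1/D}$ adjacent pairs of different colors. Each pair contributes $cs_l^D$, and (b) follows.
\end{proof}

\subsection{Sprinkling}
The difficulty in Proposition~\ref{expansion} is that $W$ may depend on $\omega$. We overcome it by hiding the variables of a sparse set of cells. The other variables determine a short list of candidates for $W$ inside these cells, and the hidden maps are unlikely to respect any candidate. Put $p=L^{-6}$.

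\begin{lemma}\label{sprinkle}
Fix constants $c_2,C_2>0$. Let $\mathcal C$ be a set of cells in one class of a generation $l\leq K$, put $s=s_l$, and let $\beta\geq p^{-2}s^D$. Let $E$ be the event that some finite union $W$ of dyadic cubes satisfies
\begin{gather}
\nu(FW\triangle W)+\osc W\leq p^2\beta,\label{h1}\\
\sum_{\mathsf c\in\mathcal C}m(W,Q_{\mathsf c}(1))\geq c_2\beta,\qquad\sum_{\mathsf c\in\mathcal C}m(W,Q_{\mathsf c}(6))\leq C_2\beta .\label{h2}
\end{gather}
Then $\Prob(E)\leq C/L$ for large $K$.
\end{lemma}

\begin{proof}
On $E$, let $W=W(\omega)$ be the first such set in a fixed enumeration. Write $h=h_+\circ g\circ h_-$, where $g$ is the layer containing $\mathcal C$, and put
\[
G=h_-\circ f\circ h_+,\qquad V_-=h_-W,\qquad V_+=gV_- .
\]
The maps $T_+=gG$ and $T_-=g^{-1}G^{-1}$ are conjugate to $F$ and $F^{-1}$ by $gh_-$ and $h_-$, respectively. These conjugacies are $2$-bi-Lipschitz and move points by at most $s/10$. By \eqref{h1},
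\begin{equation}\label{Vreg}
\nu(T_\pm V_\pm\triangle V_\pm)\leq p^2\beta,\qquad\|S1_{V_\pm}-1_{V_\pm}\|_{L^1}\leq Cp^2\beta .
\end{equation}

Let $\mathcal S\subset\mathcal C$ contain each cell with probability $p$, independently of everything else, and put $\Gamma=\bigcup_{\mathsf c\in\mathcal S}Q_{\mathsf c}(5)$. Multiplication by $1_\Gamma$ commutes with $S$. Replace the variables of the cells of $\mathcal S$ by independent copies. This gives $\tilde\omega$, $\tilde g$ and $\tilde T_\pm$, and does not change $G$. The family $\tilde\omega$ has the law of $\omega$ and is independent of $\mathcal S$. Given $(\tilde\omega,\mathcal S)$, the original maps $h_{\mathsf c}$, $\mathsf c\in\mathcal S$, are independent and have their original law.

Steps 1 and 2 are written for the sign $+$, which we omit. For the other sign, replace $g,\tilde g,G$ by their inverses.

\smallskip
\emph{Step 1: $V$ is almost invariant under $\tilde T$, especially on $\Gamma$.} Put
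\[
\mathcal D=\{z:1_V(gz)\neq1_V(\tilde gz)\}\subset\Gamma,\qquad\mathcal B=\{x:1_V(\tilde T^nx)\neq1_V(x)\}.
\]
Both $g$ and $\tilde g$ preserve $Q_{\mathsf c}(5)$, so
\[
\nu(\mathcal D\cap Q_{\mathsf c}(5))\leq2m(V,Q_{\mathsf c}(5))\leq2m(W,Q_{\mathsf c}(6)).
\]
By \eqref{h2}, $\E[1_E\,\nu(\mathcal D)]\leq Cp\beta$. If $1_V(\tilde Tx)\neq1_V(x)$, then $Gx\in\mathcal D$ or $x\in V\triangle T^{-1}V$. Hence
\[
\nu(\mathcal B)\leq n\bigl(\nu(\mathcal D)+p^2\beta\bigr),\qquad\nu(\mathcal B\cap\Gamma)\leq n\bigl(\nu(\mathcal D')+p^2\beta\bigr),
\]
where $\mathcal D'$ is the set of $z\in\mathcal D$ such that $\tilde T^{-t}G^{-1}z\in\Gamma$ for some $0\leq t<n$.

Since $\tilde T^{-1}=T^{-1}$ outside $\Gamma$, we may replace $\tilde T$ by $T$ in the definition of $\mathcal D'$. The $n$ points in that definition then depend only on $\omega$ and $z$. Let $z\in Q_{\mathsf c}(5)$. Given $\omega$ and the event $z\in\mathcal D$, the probability that one of these points lies in the cube of another cell of $\mathcal S$ is at most $np$. If one of them lies in $Q_{\mathsf c}(5)$ itself, then $z$ corresponds under the conjugacy to a point which returns within $11s$ in at most $n$ iterates of $F^{\pm1}$. By Lemma~\ref{returns} and \eqref{HS}, such $z$ have expected measure at most $Ls^D$. Thus
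\[
\E[1_E\,\nu(\mathcal D')]\leq Cnp^2\beta+pLs^D\leq CLp^2\beta .
\]

Put $\mathcal A=SU_{\tilde T}^nS$. By \eqref{HS} and the independence of $\tilde\omega$ and $\mathcal S$, we have $\E\|1_\Gamma\mathcal A\|_{HS}^2\leq pL$. Recall that $n\leq L$. By Markov's inequality, after removing from $E$ an event of probability $C/L$, we have for both signs
\begin{equation}\label{good}
\begin{gathered}
\|\mathcal A\|_{HS}^2\leq L^2,\qquad\|1_\Gamma\mathcal A\|_{HS}^2\leq pL^2,\\
\nu(\mathcal B)\leq L^2p\beta,\qquad\nu(\mathcal B\cap\Gamma)\leq L^3p^2\beta .
\end{gathered}
\end{equation}
Moreover $O_{\mathsf c}(1_{V_+})\geq\frac12m(W,Q_{\mathsf c}(1))$, and these last numbers are at most $Cs^D$. By \eqref{h2} and Chebyshev's inequality, after removing a further event of probability $Cs^D/(p\beta)\leq Cp$,
\begin{equation}\label{energy}
\sum_{\mathsf c\in\mathcal S}O_{\mathsf c}(1_{V_+})\geq cp\beta .
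\end{equation}

\smallskip
\emph{Step 2: a short list of candidates.} Let $w=1_V$. We have
\[
\mathcal Aw-w=SU_{\tilde T}^n(Sw-w)+S(U_{\tilde T}^nw-w)+(Sw-w).
\]
Both $w$ and $\mathcal Aw$ take values in $[0,1]$. Hence \eqref{Vreg} and \eqref{good} give
\begin{gather*}
\|w\|^2-\|\mathcal Aw\|^2\leq2\|\mathcal Aw-w\|_{L^1}\leq CL^2p\beta,\\
\|1_\Gamma(\mathcal Aw-w)\|^2\leq CL^3p^2\beta .
\end{gather*}
Let $\mathcal H$ be the span of the eigenvectors of $\mathcal A^*\mathcal A$ with eigenvalue at least $\frac12$. It depends only on $\tilde\omega$ and has dimension at most $2L^2$. Since $\mathcal A$ is a contraction,
\[
\dist(w,\mathcal H)^2\leq2\bigl(\|w\|^2-\|\mathcal Aw\|^2\bigr)\leq CL^2p\beta .
\]
Choose, as a function of $\tilde\omega$, a $\delta^D$-net of the unit ball of $\mathcal H$ with at most $\exp(CKL^2)$ elements. A \emph{candidate} is a function $\mathcal Aw'$, with $w'$ in the net, truncated so as to take values in $[0,1]$.

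As $\delta^{2D}\leq p\beta$, some $w'$ in the net has $\|w'-w\|^2\leq CL^2p\beta$. By \eqref{good}, its candidate $\hat w$ satisfies
\begin{equation}\label{approx}
\|1_\Gamma(\hat w-w)\|^2\leq C\,pL^2\cdot L^2p\beta+CL^3p^2\beta\leq CL^{-2}p\beta .
\end{equation}

\smallskip
\emph{Step 3: no pair of candidates fits.} We have $1_{V_-}=1_{V_+}\circ g$, and $g$ preserves $\Gamma$. By \eqref{energy} and \eqref{approx}, on what remains of $E$ there are candidates $\hat w_+$ and $\hat w_-$ with
\begin{equation}\label{fit}
\sum_{\mathsf c\in\mathcal S}O_{\mathsf c}(\hat w_+)\geq cp\beta,\qquad
\sum_{\mathsf c\in\mathcal S}\int_{Q_{\mathsf c}(5)}|\hat w_+\circ h_{\mathsf c}-\hat w_-|^2d\nu\leq CL^{-2}p\beta .
\end{equation}
Condition on $(\tilde\omega,\mathcal S)$, and fix a pair of candidates satisfying the first inequality. The terms of the second sum are independent and lie in $[0,Cs^D]$. By \eqref{localP}, the mean of the sum is at least $ca_K^2p\beta\geq cL^{-1}p\beta$. For large $K$, the second inequality in \eqref{fit} thus requires the sum to be less than half its mean. By Chernoff's bound this has probability at most
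\[
\exp(-cL^{-1}p\beta s^{-D})\leq\exp(-cL^5).
\]
There are at most $\exp(CKL^2)$ pairs, and $K\leq L$. A union bound finishes the proof.
\end{proof}

\subsection{Proof of Proposition~\ref{expansion}}
Take $\gamma=p^6$. By approximation it is enough to treat finite unions of dyadic cubes. Suppose that such a set $W$ has measure $v\in[\delta,\frac12]$ and $\partial W<\gamma v$.

Choose $l$ with $s_l\leq p^3v^{1/D}<2s_l$. Since $v^{1/D}\geq\delta^{1/2}$, we have $k_0\leq l\leq K$ for large $K$. By Lemma~\ref{sets}(b),
\[
cp^3v\leq b_l(W,2)\leq b_l(W,3)\leq Cv .
\]
The radii $R_j=2+6js_l$, $0\leq j\leq K$, are at most $3$. As $2^K$ is much larger than $p^{-3}$, there is $j<K$ with $b_l(W,R_{j+1})\leq2b_l(W,R_j)$. Let $\beta$ be the power of $2$ with $\beta\leq b_l(W,R_j)<2\beta$. Let $\mathcal C$ consist of the cells in $\Sigma_{R_j}$ of a class which contributes most to $b_l(W,R_j)$.

Then \eqref{h2} holds, its second part by \eqref{chain}. Since $D\geq2$,
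\[
\beta\geq cp^3v\geq cp^{3-3D}s_l^D\geq p^{-2}s_l^D .
\]
By Lemma~\ref{sets}(a), the left side of \eqref{h1} is at most $Ca_K^{-2}p^6v\leq p^2\beta$. So the event of Lemma~\ref{sprinkle} occurs for these data.

There are at most $CK^3$ possibilities for $l$, $j$, $\beta$ and the class. Hence a set $W$ as above exists with probability at most $CK^3/L$. This is summable in $K$, and the Borel--Cantelli lemma proves the proposition. \qed

\end{document}
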